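\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lessapprox}

\begin{document}
\begin{center}
{\Large\sc Solutions to a nonlinear Schr\"odinger equation with an arbitrary periodic potential and frequency inside the spectrum}

\vspace{5mm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We look for solutions of $-\Delta u+V(x)u-\lambda u=g(x,u)$ on $\R^N$ that vanish at infinity, where $V$ is periodic, $\lambda$ belongs to the spectrum of $-\Delta+V$, and $g$ behaves like $\Gamma(x)|u|^{p-2}u$ for small $u$. Let $p\ge 28/5$ if $N\ge3$ and $p\ge 9$ if $N=2$. For every $V$ and all such $\lambda$ outside a discrete set we find infinitely many geometrically distinct solutions. Nothing is assumed about the Fermi surface, and subcritical powers are included for $N=2,3$. The result has no linear counterpart: for every finite $q$ there are admissible $V$ and $\lambda$ for which the linear equation with a compactly supported source need not be solvable in $L^q$. The proof cancels the slowly decaying part of the radiation by the self-interaction of sparse random waves.
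\end{abstract}

\section*{Introduction}
\setcounter{section}{1}

The subject of this paper is the problem
\begin{equation}\label{NSE}
\left\{\begin{array}{ll}
-\Delta u+V(x)u-\lambda u=g(x,u)&\hbox{for }x\in\R^N,\\
u(x)\to0&\hbox{as }|x|\to\infty,
\end{array}\right.
\end{equation}
where $N\ge2$ and $V$, $g$ are periodic in $x$. Its solutions describe localized standing waves of frequency $\lambda$ in a periodic nonlinear medium, such as a photonic crystal \cite{Pankov}. The spectrum of $S:=-\Delta+V$ is a union of bands, and the available methods depend on the position of $\lambda$. For $\lambda\notin\sigma(S)$ and a superlinear subcritical $g$, variational arguments give solutions for every periodic $V$ \cite{KS,Pankov,SW}. Bartsch and Ding \cite{BD} reached the left endpoints of the gaps. There Mederski \cite{Med} obtained ground states and, for odd $g$, infinitely many solutions under a Nehari type condition.

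Inside the bands, (\ref{NSE}) is a nonlinear Helmholtz equation. For constant $V$ it was solved by Guti\'errez \cite{Gut} with a fixed point argument and by Ev\'equoz and Weth \cite{EW1,EW2} with variational methods; see also \cite{Man2}. The closest earlier work is that of Mandel \cite{Man1}. He proved an $L^p$ limiting absorption principle for periodic operators and used it to solve (\ref{NSE}) for powers $\frac{2(N+1)}{N-1}<p<2^*$, where $2^*=\frac{2N}{N-2}$ for $N\ge3$ and $2^*=\infty$ for $N=2$. He assumes that the Bloch eigenfunctions are uniformly bounded and that the Fermi surface is a regular closed hypersurface of positive Gaussian curvature, and he verifies this for nearly constant separable potentials in the plane at low frequencies. In general a Fermi surface may have flat points, and it may be singular where bands cross.

Our aim is to solve (\ref{NSE}) inside the bands for {\em every} periodic potential, in a range of exponents that does not depend on the potential. We assume the following.\medskip

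\noindent{\bf(V)} $V\in L^\infty(\R^N,\R)$ is $\Z^N$-periodic.

\noindent{\bf(G1)} $g:\R^N\times\R\to\R$ is continuous and $\Z^N$-periodic in $x$.

\noindent{\bf(G2)} For some $p$, with $p\ge 28/5$ if $N\ge3$ and $p\ge9$ if $N=2$,
$$|g(x,s)-g(x,t)|\le C(|s|+|t|)^{p-2}|s-t|\quad\hbox{for }|s|,|t|\le1.$$

\noindent{\bf(G3)} For some continuous periodic $\Gamma\not\equiv0$ that does not change sign,
$$\big|g(x,s)-\Gamma(x)|s|^{p-2}s\big|\le C|s|^{2p-3}\quad\hbox{for }|s|\le1.$$

Examples are $\pm|u|^{p-2}u$ and the model $\Gamma(x)u\ln(1+|u|^{p-2})$ of \cite{Med}. Solutions are {\em geometrically distinct} if they are not $\Z^N$-translates of each other. In Section \ref{SecFB} we define the set $\cT\subset\sigma(S)$ of thresholds. It depends only on $V$ and has finitely many points in each bounded interval. We prove three theorems.

\begin{Th}\label{Th1}
Assume $(V)$ and $(G1)$--$(G3)$, and let $\lambda\in\sigma(S)\setminus\cT$. Then $(\ref{NSE})$ has infinitely many geometrically distinct solutions that belong to $W^{2,t}(\R^N)$ for $p\le t<\infty$. More precisely, $S\phi=\lambda\phi$ has real solutions $\phi\ne0$ with $\phi(x)=O(|x|^{-(N-1)/2})$, and for each of them and all small $\eps>0$ there is such a solution $u_\eps$ of $(\ref{NSE})$ with $|u_\eps-\eps\phi|_\infty=o(\eps)$.
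\end{Th}

Together with the theory in the gaps, this removes the spectral hypothesis from the superlinear problem, up to a discrete set of frequencies.

\begin{Th}\label{Th2}
Assume $(V)$ and $(G1)$--$(G3)$ with $V$ continuous. Suppose that $|g(x,s)|\le C(1+|s|^{r-1})$ for some $2<r<2^*$, that $s^{-2}\int_0^sg(x,t)\,dt\to\infty$ uniformly in $x$ as $|s|\to\infty$, and that $g(x,s)/|s|$ increases strictly on each half-line. Then $(\ref{NSE})$ has a nontrivial solution for every $\lambda\in\R\setminus\cT$, and infinitely many geometrically distinct ones if $g$ is odd in $s$. This applies to $g=|u|^{p-2}u$ when $N=3$, $28/5\le p<6$, and when $N=2$, $p\ge9$.
\end{Th}

The methods of \cite{Gut,EW2,Man1,Man2} start by inverting $S-\lambda$ between Lebesgue spaces. For a general potential this can only work for exponents above a bound depending on $V$, and there is no uniform bound.

\begin{Th}\label{Th3}
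For every $N\ge2$ and $1<q<\infty$ there are a trigonometric polynomial $V$, a frequency $\lambda\in\sigma(S)\setminus\cT$ and $f\in C_c^\infty(\R^N)$ such that $(S-\lambda)u=f$ has no solution in $L^q(\R^N)$.
\end{Th}

The obstruction comes from flat points of the Fermi surface, which emit beams that hardly spread. We show that these beams travel in only finitely many directions. If one subtracts from a source suitable averages of it along long segments in these directions, the remaining response decays like $|x|^{-1/2}$. The averages are then produced by the nonlinearity itself. We add small solutions of the linear equation, focused at sparse random points, with amplitudes $X$ such that $\E X=0$ while $\E|X|^{p-2}X$ is prescribed. The sampling error is treated in the same way at the next, larger scale. Cancelling an error by the self-interaction of a correction is the principle of Nash's iteration \cite{Nash} and of convex integration \cite{DS}, and the sampling is a form of Maurey's empirical method \cite{Pisier}.

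The solutions in Theorem \ref{Th1} are small, and we do not claim that they are ground states or square integrable. The exponents $28/5$ and $9$ come from the method; in particular, the cubic nonlinearity is not covered.

Section \ref{SecFB} contains the linear theory. In Section \ref{SecSources} we approximate arbitrary sources by nonlinear ones, and in Section \ref{SecRandom} we estimate the random waves. Theorems \ref{Th1} and \ref{Th2} are proved in Section \ref{SecExist}, and Theorem \ref{Th3} in Section \ref{SecFlat}.

\section{Floquet--Bloch setting}\label{SecFB}

Put $H:=S-\lambda$, $\gamma:=p-2$, $Q:=[0,1)^N$, $\la x\ra:=1+|x|$ and $\Phi(x):=\la x\ra^{-(N-1)/2}$. Our assumptions on $p$ imply that $\Phi^\gamma$ and $\la x\ra^{1/2}\Phi^{p-1}$ are integrable. The symbol $|\cdot|_t$ stands for the norm of $L^t(\R^N)$ or of $\ell^t(\Z^N)$, and $B_R$ is the closed ball of radius $R$ about $0$. For a sequence $\beta$ on $\Z^N$ let $\beta*f:=\sum_n\beta(n)f(\cdot-n)$. We measure solutions and sources by
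$$[u](n):=C_N\|u\|_{W^{1,N+1}(n+Q)},\qquad \|f\|:=\sum_{n\in\Z^N}\|f\|_{L^\infty(n+Q)},$$
where $C_N$ is such that $|u|\le[u](n)$ on $n+Q$. With $Q':=(-1,2)^N$, interior elliptic estimates give
\begin{equation}\label{ell}
[u](n)\le C\big(\|u\|_{L^2(n+Q')}+\|Hu\|_{L^\infty(n+Q')}\big).
\end{equation}
Let $\cW$ be the space of real solutions of $H\phi=0$ with $[\phi]=O(\Phi)$.

We call a set or map {\em definable} if it is globally subanalytic. We use the following standard facts \cite{vdDM,YC}. Definable sets admit finite cell decompositions, and definable choice holds. A definable function is analytic off a nowhere dense definable set. In a definable family of subsets of $\R$, or of functions on $\R$, the number of components, or of intervals of monotonicity, is bounded. A positive definable function of $r>0$ exceeds a power of $r$ near $0$. The $r$-neighbourhood of a bounded nowhere dense definable set has volume $O(r)$.

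Let $S(k):=(-i\nabla+k)^2+V$ and $H(k):=S(k)-\lambda$ act on $L^2(\R^N/\Z^N)$; see \cite{Kuch} for background. The {\em Fermi surface} $F:=\{k\in\R^N:\ker H(k)\ne0\}$ is closed and $2\pi\Z^N$-periodic, and it is nonempty if and only if $\lambda\in\sigma(S)$. A {\em Bloch wave} is a function $e^{ik\cdot x}\psi(x)$ with $k\in F$ and $\psi\in\ker H(k)$. We call $\lambda$ {\em regular} if for each $k\in F$ there is $e\in\R^N$ such that the form of $\partial_eH(k)$ is positive definite on $\ker H(k)$. The remaining $\lambda$ form the set $\cT$.

Define $R(k):=e^{ik\cdot x}H(k)^{-1}e^{-ik\cdot x}$ on $L^2(Q)$. If $f$ is supported in $Q$ and $u=R(k)f$ is extended by $u(x+n)=e^{ik\cdot n}u(x)$, then
\begin{equation}\label{quasi}
Hu=\sum_ne^{ik\cdot n}f(\cdot-n),
\end{equation}
also for complex $k$. Near $k_0\in F$, the Schur complement formula for the $m$-dimensional space $\ker H(k_0)$ reads
\begin{equation}\label{Schur}
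R(k)=E_0(k)+E_+(k)M(k)^{-1}E_-(k).
\end{equation}
Here $E_0$, $E_\pm$ and the $m\times m$ matrix $M$ are holomorphic, $M$ is Hermitian for real $k$, and $\dim\ker M(k)=\dim\ker H(k)$. Moreover $M(k_0)=0$, and $\partial_eM(k_0)$ is the compression of $\partial_eH(k_0)$ to the kernel.

The argument of the first lemma goes back to G\'erard and Nier \cite{GN}.

\begin{Lem}\label{LemThr}
Let $V_s$ be real periodic potentials depending analytically on $s$ in a compact interval, with $\partial_sV_s\le-c<0$. Then $0$ is regular for $-\Delta+V_s$ for all but finitely many $s$. In particular, $\cT$ has no finite accumulation point.
\end{Lem}
\begin{proof}
Let $H_s(k)$ be the Bloch operators. By Schur reduction, the set of $(s,k)$ with $k\in[-\pi,\pi]^N$ and $\dim\ker H_s(k)=m$ is definable, and only finitely many $m$ occur. Decompose these sets into $C^1$ cells, with $s$ as first coordinate. Apart from finitely many values of $s$, each of their points lies on a $C^1$ curve $(s,k(s))$ along which $m$ is constant. Along this curve the projection onto the kernel is a Riesz projection, so it is of class $C^1$. Differentiating $H_s(k(s))\psi(s)=0$ gives $\la\partial_eH_s\psi,\psi\ra=-\la\partial_sV_s\psi,\psi\ra\ge c\la\psi,\psi\ra$ with $e=k'(s)$. For the last claim take $V_s=V-s$.
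\end{proof}

Until the end of Section \ref{SecExist} we fix $\lambda\in\sigma(S)\setminus\cT$. Near $k_0\in F$ we use orthonormal coordinates $k-k_0=(\xi,\tau)\in\R^{N-1}\times\R$, with $\tau$ along $e$.

\begin{Lem}\label{LemSheets}
There are $r>0$ and a closed ball $D$ about $0$ such that
\begin{equation}\label{poles}
R(\xi,\tau)=\sum_{i=1}^m\frac{\Pi_i(\xi)}{\tau-\mu_i(\xi)}+R_0(\xi,\tau)\quad\hbox{for }\xi\in D,\ \tau\in\C,\ |\tau|<r.
\end{equation}
Here $R_0$ is smooth, the $\mu_i$ are real, Lipschitz and definable, and $\Pi_i=E_+\pi_iE_-$, where $E_\pm$ are evaluated at $(\xi,\mu_i(\xi))$ and $\pi_i$ is a bounded definable matrix function.
\end{Lem}
\begin{proof}
Near the origin $\partial_\tau M\ge c>0$. So the $i$-th eigenvalue of $M(\xi,\tau)$ increases in $\tau$ with slope at least $c$, and it is Lipschitz in $\xi$. If $D$ is small, it has exactly one zero $\mu_i(\xi)$ in $[-r,r]$, and $\mu_i$ is Lipschitz and definable with $|\mu_i|\le r/2$. For complex $\tau$,
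$$\mathrm{Im}\,M(\xi,\tau)=\mathrm{Im}\,\tau\,\big(\partial_\tau M(\xi,\mathrm{Re}\,\tau)+O(|\mathrm{Im}\,\tau|^2)\big),$$
hence $|M^{-1}|\le C/|\mathrm{Im}\,\tau|$. Thus the poles of $M(\xi,\cdot)^{-1}$ are real and simple, with bounded residues. Let $\pi_i$ be the residue at $\mu_i$ divided by $\#\{i':\mu_{i'}=\mu_i\}$. The remainder $R_0$ is the Cauchy integral of $R$ over $|\tau|=r$, so it is smooth.
\end{proof}

\begin{Lem}\label{LemWaves}
$(a)$ Each $\mu_i$ satisfies $\det\nabla^2\mu_i\ne0$ on a dense open subset of $D$.\\
$(b)$ Every Bloch wave lies in the weak$^*$ closure of $\cW+i\cW$ in $L^\infty(\R^N)$. In particular $\cW\ne\{0\}$.
\end{Lem}
\begin{proof}
$(a)$ Otherwise $\nabla^2\mu_i$ has constant rank less than $N-1$ on an open set. The level sets of $\nabla\mu_i$ are then locally affine \cite{HN}, so $F$ contains a segment. By the analytic Fredholm theorem $F$ contains the whole line. Being closed and periodic, it then contains a line $k+\R v$ with $v\in\Z^N\setminus\{0\}$. Hence $H(k+zv)$ is not invertible for any $z\in\C$. Following Thomas \cite{Thomas}, choose $\mathrm{Re}\,z$ with $v\cdot(k+v\,\mathrm{Re}\,z)=\pi$. Then $|\mathrm{Im}(2\pi n+k+zv)^2|\ge2\pi|\mathrm{Im}\,z|$ for all $n\in\Z^N$. So $H(k+zv)$ is invertible for large $\mathrm{Im}\,z$, a contradiction.

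$(b)$ For $f\in L^2(Q)$, the function $\Pi_i(\xi)f$ extends to a Bloch wave $\psi_{i,\xi}$ with quasimomentum $k_0+(\xi,\mu_i(\xi))$. These waves are uniformly bounded by (\ref{ell}). Let $D_1$ be the dense open set on which all $\mu_i$, $\pi_i$ are analytic and all $\det\nabla^2\mu_i\ne0$. If $\chi\in C_c^\infty(D_1)$, then $\int\chi(\xi)\psi_{i,\xi}\,d\xi\in\cW+i\cW$ by stationary phase \cite[Ch.~VIII]{Stein} and (\ref{ell}). Concentrating $\chi$, we see that $\psi_{i,\xi}$ is in the closure for $\xi\in D_1$. The sum $\sum_i\Pi_i(\xi)$ is a contour integral of $R$, so it is continuous. At $\xi=0$ it equals $E_+(\partial_\tau M)^{-1}E_-$, whose range consists of all Bloch waves at $k_0$. Now let $\xi\to0$ in $\sum_i\psi_{i,\xi}$.
\end{proof}

\subsection{Averaged Green function}

The next lemma shows that a sheet has only finitely many tangent planes at its flat points, including limiting ones at singularities.

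\begin{Lem}\label{LemFlat}
Let $\mu:D\to\R$ be Lipschitz and definable, and analytic on the dense open definable set $D_0$. There are finitely many affine functions $\ell$ such that $\min_\ell|\mu-\ell|\le C|\nabla^2\mu|$ on $D_0$.
\end{Lem}
\begin{proof}
Let $J:=(\nabla\mu,\mu-\xi\cdot\nabla\mu)$ be the coefficients of the tangent affine function. Then $J$ is bounded and $|dJ|\le C|\nabla^2\mu|$. Put
$$Z_\theta:=\{\xi\in D_0:|\nabla^2\mu|\le\theta\},\qquad\mathcal L:=\bigcap_{\theta>0}\overline{J(Z_\theta)}.$$
Suppose that $\mathcal L$ is infinite. Then one of its coordinate projections, say the first, contains an interval. For each $\theta$ the set $J_1(Z_\theta)$ contains this interval up to finitely many points. Choose $\xi_\theta(s)\in Z_\theta$, definable in $(\theta,s)$, with $J_1(\xi_\theta(s))=s$. Then $1\le C\theta|\xi_\theta'|$ almost everywhere. But $\int|\xi_\theta'|\,ds$ is bounded uniformly in $\theta$, since each coordinate has boundedly many intervals of monotonicity. So $\mathcal L$ is finite.

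It remains to show that $d(\xi):=\mathrm{dist}(J(\xi),\mathcal L\cup\{0\})\le C|\nabla^2\mu(\xi)|$. If not, there is a definable curve with $|\nabla^2\mu(\xi(s))|<s\,d(\xi(s))$ for $s\downarrow0$. It has finite length, and $|\nabla^2\mu(\xi(s))|$ tends to $0$, monotonically for small $s$. Hence $J(\xi(s))$ tends to a point of $\mathcal L$, and integration of $dJ$ gives $d(\xi(s))\le C|\nabla^2\mu(\xi(s))|$. This is a contradiction.
\end{proof}

We now invert $H$ up to a spread-out source. The averaging below acts as a factor that damps the flat points, in the spirit of \cite{SS}.

\begin{Lem}\label{LemGreen}
There are $C_0\ge1$, $\kappa_0>0$, an even sequence $\cG\ge0$ with $\cG(0)\ge1$, and real sequences $K_T$ $(T\ge1)$ supported in $B_{C_0T}$, such that for all $y$ and all $r\ge1$
\begin{gather}
\cG(n)\le C\la n\ra^{-\kappa_0},\qquad\sum_{|n-y|\le r}\cG(n)^2\le Cr,\label{Gprop}\\
|K_T|_1\le C_0,\qquad\sum_{|n-y|\le r}|K_T(n)|\le C_0\,r/T,\label{Kprop}
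\end{gather}
and the following holds. If $\Psi$ is real and $|\Psi|\le\Phi^{p-1}$, there are real $U$, $\varrho$ and a sequence $\beta\ge0$ with $|\beta|_1\le C$ such that
\begin{gather}
HU=\Psi-K_T*\Psi+\varrho,\qquad|\varrho|\le CT^{-1}\Phi^{p-1},\label{Ueq}\\
[U]\le\beta*\cG,\qquad[U](n)\le C\la n/T\ra^{-1/2}.\label{Uest}
\end{gather}
The constants do not depend on $T$ or $\Psi$.
\end{Lem}
\begin{proof}
{\em Step 1. Definitions.} Take a finite smooth partition of unity $1=\chi_0+\sum_{j\ge1}\chi_j$ on $\R^N/2\pi\Z^N$. Here $\chi_0$ vanishes near $F$, and each other $\chi_j$ lifts to a function supported inside a patch from Lemma \ref{LemSheets}. For $x\in\R^N$ and $j\ge1$ put
$$I_j(x):=\int e^{ik\cdot x}\chi_j(k)R(\xi,\tau-i0)\frac{dk}{(2\pi)^N},\qquad J_j(x):=\int e^{ik\cdot x}\chi_j(k)\frac{dk}{(2\pi)^N}.$$
For $n\in\Z^N$ define $I_0(n)$ likewise by integrating $\chi_0R$ over the torus. It decays rapidly.

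Apply Lemma \ref{LemFlat} to all sheets of the $j$-th patch. For each resulting $\ell$ write $\tau-\ell(\xi)=\omega\cdot k+\omega_0$; note that $|\omega|\ge1$. With a smooth probability density $\zeta$ supported in $[-1,1]$ let
$$A_\ell f(x):=\int\zeta(s)e^{-isT\omega_0}f(x-sT\omega)\,ds,\qquad L_j:=\prod_\ell(1-A_\ell).$$
The symbol of $L_j$ is $m_T(\xi,\tau):=\prod_\ell\big(1-\hat\zeta(T(\tau-\ell(\xi)))\big)$. Set
$$\mathcal U(n):=I_0(n)+\sum_jL_jI_j(n),\qquad\tilde K(n):=\sum_j(1-L_j)J_j(n).$$
Let $f$ be supported in $Q$ and put $U(x+n):=(\mathcal U(n)f)(x)$ for $x\in Q$. Integrating (\ref{quasi}), with $\tau-i\epsilon$ in place of $\tau$ in the patches, and letting $\epsilon\downarrow0$, we get
\begin{equation}\label{cell}
HU=f-\tilde K*f.
\end{equation}
Each $1-L_j$ is convolution with a measure supported in $B_{CT}$. Its total variation is at most $C$, and at most $Cr/T$ on any ball of radius $r$. As $J_j$ is a Schwartz function, $\tilde K$ satisfies (\ref{Kprop}) for a large $C_0$, and $|\tilde K(n)|\le C_M|n|^{-M}$ for $|n|>C_0T$ and every $M$. Let $K_T$ be the restriction of $\mathrm{Re}\,\tilde K$ to $B_{C_0T}$.

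{\em Step 2. Bounds for $I_j$.} Write $x=(x',t)$ in the coordinates of the patch. By (\ref{poles}), up to a rapidly decaying term, $e^{-ik_0\cdot x}I_j(x)$ is the sum over the sheets of
\begin{equation}\label{osc}
\int_De^{i(x'\cdot\xi+t\mu(\xi))}\,\Theta(\xi,\mu(\xi),t)\,\Pi(\xi)\,d\xi,
\end{equation}
where $\Theta(\xi,\mu,t)=i(2\pi)^{-N}\int_{-\infty}^t\int\chi_j(\xi,\mu+s)e^{it's}\,ds\,dt'$. The functions $\Theta(\cdot,\cdot,t)$ are bounded in $C^1$, and they converge at the rate $O(|t|^{-1})$ as $t\to\pm\infty$. So $I_j$ is bounded. Since $\Pi$ has rank at most $m$, Plancherel's theorem in $x'$ for the Hilbert--Schmidt norm gives
\begin{equation}\label{AH}
\int_{|x-y|\le r}|I_j(x)|^2\,dx\le Cr\quad\hbox{for }r\ge1,
\end{equation}
where $|I_j|$ is the operator norm.

We estimate (\ref{osc}) by van der Corput's lemma \cite[Ch.~VIII]{Stein} on parallel lines. On each line, $D_0$ splits into boundedly many intervals on which the derivative of $\mu$, the functions $\mu-\ell$, and the real and imaginary parts of the entries of $\pi$ are monotone. In particular, the amplitude has bounded variation on these intervals.

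Let $C_1:=1+2\max_i\mathrm{Lip}\,\mu_i$. If $|x'|\ge C_1|t|$, the first derivative test in the direction of $x'$ bounds (\ref{osc}) by $C/|x|$. Otherwise $|t|\ge c|x|$. The set $\{\theta\le|\nabla^2\mu|<2\theta\}$ splits, definably in $\theta$, into boundedly many pieces on each of which $|\partial_v^2\mu|\ge c\theta$ for one unit vector $v$ and $|\mu-\ell|\le C\theta$ for one $\ell$. By the second derivative test this set contributes at most $C(|t|\theta)^{-1/2}$. Summing over dyadic values, we bound (\ref{osc}) by $C\,\mathrm{vol}\,Z_\theta+C(|t|\theta)^{-1/2}$ for any $\theta>0$.

By Lemma \ref{LemWaves}$(a)$ the compact set $Y:=D\setminus\{\xi\in D_0:\nabla^2\mu\neq0\}$ is nowhere dense. The minimum of $|\nabla^2\mu|$ outside the $r$-neighbourhood of $Y$ is positive and definable, so it exceeds a power of $r$. Hence $\mathrm{vol}\,Z_\theta$ is bounded by a positive power of $\theta$. Taking $\theta=|t|^{-1/2}$ we obtain $|I_j(x)|\le C\la x\ra^{-\kappa_0}$ for some $\kappa_0\in(0,1)$.

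{\em Step 3. We claim that $|L_jI_j(x)|\le C\la x/T\ra^{-1/2}$.} We may assume that $|x|/T$ is large. If $|x'|\ge2C_1|t|$, the bound $C/|x|$ applies to all translates occurring in $L_j$. Otherwise we may replace $\Theta$ by its limit in all these translates, with an error $O(1/|x|)$. Then $L_j$ inserts the factor $m_T(\xi,\mu(\xi))$ into (\ref{osc}). This factor vanishes where $\nabla^2\mu=0$. On the intervals of the pieces above, its supremum and its variation are at most $C\min\{1,T\theta\}$. The claim follows from
$$\sum_{\theta\in2^{\Z}}\min\{1,T\theta\}(|t|\theta)^{-1/2}\le C(T/|t|)^{1/2}.$$

{\em Step 4. Conclusion.} Put
$$\cG_1(n):=\la n\ra^{-N-1}+\sum_j\int|I_j(y)|\la n-y\ra^{-N-1}dy,\qquad\cG(n):=\cG_1(n)+\cG_1(-n).$$
Step 2 gives (\ref{Gprop}). Since $I_j$ has compact Fourier support, $|I_j(x)|\le C\cG(n)$ for $|x-n|\le\sqrt N$. Therefore $|\mathcal U|\le\beta*\cG$ with $|\beta|_1\le C$. Now split $\Psi$ into its restrictions to the cells $y+Q$, sum the corresponding solutions of (\ref{cell}) and take the real part. This gives (\ref{Ueq}) with $\varrho=(K_T-\mathrm{Re}\,\tilde K)*\Psi$. The bounds (\ref{Uest}) follow from (\ref{ell}), Step 3, the inequality $\la(n-y)/T\ra^{-1/2}\le\la y\ra^{1/2}\la n/T\ra^{-1/2}$ and the summability of $\la y\ra^{1/2}\Phi^{p-1}$.
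\end{proof}

For a sequence $f$ we set $|f|_\cG:=\sup_y\sum_n|f(n)|\,\cG(n-y)$. Then $|f|_\cG\le C|f|_1$ and $|\beta*f|_\cG\le|\beta|_1|f|_\cG$. By (\ref{Gprop}),
\begin{equation}\label{Kato}
|f|_\cG\le CR^{1/2}|f|_2\quad\hbox{if $f$ is supported in $B_R$, $R\ge1$.}
\end{equation}

\section{Nonlinear sources}\label{SecSources}

Let $g_0(x,s):=\Gamma(x)|s|^\gamma s$. We show that, modulo the range of $H$, any source can be approximated by self-interactions of waves from $\cW$. The first lemma is a Tauberian argument of Wiener--Beurling type.

\begin{Lem}\label{LemDense}
The functions $g_0(\cdot,\phi)$ with $\phi\in\cW$ and $H\zeta$ with $\zeta\in C_c^\infty(\R^N)$ span a dense subspace of $L^1(\R^N)$.
\end{Lem}
\begin{proof}
Their annihilator $\mathcal A\subset L^\infty(\R^N,\C)$ is weak$^*$ closed and $\Z^N$-invariant, and it consists of solutions of $Hv=0$. Suppose that $0\ne v\in\mathcal A$.

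Given a small $r>0$, a partition of unity on the torus yields a smooth $\chi$, supported in a ball of radius $r$ about some $k^r$, whose sequence of Fourier coefficients satisfies $v_r:=\check\chi*v\ne0$. Then $v_r\in\mathcal A$. After normalization and a lattice translation, $|v_r|_\infty=1$ and $\sup_Q|v_r|\ge1/2$. By Bernstein's inequality, $|v_r(\cdot+n)-e^{ik^r\cdot n}v_r|_\infty\le C_nr$ for $n\in\Z^N$. In view of (\ref{ell}), along a sequence $r\to0$ the functions $v_r$ converge locally uniformly to a Bloch wave $\psi\in\mathcal A\setminus\{0\}$.

Fix $\phi\in\cW\setminus\{0\}$. For $\phi'\in\cW$, differentiating $\int g_0(x,\phi+s\phi')\psi\,dx=0$ at $s=0$ gives $\int\Gamma|\phi|^\gamma\phi'\psi\,dx=0$. Since $|\phi|^\gamma\in L^1$, Lemma \ref{LemWaves}$(b)$ allows us to take $\phi'=\bar\psi$. Thus $\Gamma|\phi|^\gamma|\psi|^2\equiv0$. This is impossible, because by unique continuation neither $\phi$ nor $\psi$ vanishes on an open set.
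\end{proof}

\begin{Lem}\label{LemAtoms}
For every $\theta>0$ there are $\phi^1,\dots,\phi^L\in\cW$ and $C>0$ such that, with $\Psi^l:=g_0(\cdot,\phi^l)$, every real $f$ with $|f|\le\mathbf 1_Q$ can be written as
$$f=\sum_ld^l\Psi^l+Hz+r,$$
where $\sum_l|d^l|\le C$, $[z]\le C\Phi^{p-1}$, $|Hz|\le C\Phi^{p-1}$ and $\|r\|\le\theta$.
\end{Lem}
\begin{proof}
For $s\le1$ the kernel of $e^{-sH}$ is bounded by a multiple of the heat kernel. Hence $\|e^{-H}f\|\le C_2|f|_1$, and both $e^{-H}$ and $Z:=\int_0^1e^{-sH}ds$ preserve bounds of the form $C\Phi^{p-1}$. Also $HZ=1-e^{-H}$.

The set $\{e^{-H}f:|f|\le\mathbf 1_Q\}$ is bounded in $H^2$ and has uniform Gaussian tails, so it is relatively compact in $L^1$. By Lemma \ref{LemDense} it has a finite $(\theta/C_2)$-net of functions $\sum_ld^l\Psi^l+H\zeta$. Write $e^{-H}f=\sum_ld^l\Psi^l+H\zeta+r_0$ with $|r_0|_1\le\theta/C_2$, and note that $|r_0|\le C\Phi^{p-1}$. Then $r:=e^{-H}r_0$ and $z:=Zf+\zeta+Zr_0$ are as required, by (\ref{ell}).
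\end{proof}

For $c:\Z^N\to\R^L$ we abbreviate $c*\Psi:=\sum_lc^l*\Psi^l$ and $|c|(n):=\sum_l|c^l(n)|$. Norms of $c$ are those of $|c|$.

\section{Random waves}\label{SecRandom}

We first fix the parameters. Let
$$(\alpha,\nu):=(7/25,\,1)\ \hbox{ if }N\ge3,\qquad(\alpha,\nu):=(3/20,\,1/2)\ \hbox{ if }N=2,$$
and $t_0:=p-1-\frac1{25}$. Since $\gamma\ge18/5$, respectively $\gamma\ge7$, we have
\begin{equation}\label{num}
\alpha\gamma>1,\qquad3\alpha<\nu,\qquad\tfrac12-\tfrac1{t_0}\ge\alpha,\qquad p>5 .
\end{equation}
The letter $\eta$ denotes positive exponents that depend only on $N$ and $p$. We write $A\les B$ for $A\le CT^{M\kappa}B$, where $M$ depends only on $N$ and $p$. The number $\kappa>0$ is chosen so small, depending only on $N$ and $p$, that such losses are absorbed by each of the finitely many power gains below. Then we fix $\Lambda\ge(6C_0)^{1/\kappa}$ and apply Lemma \ref{LemAtoms} with $\theta:=\frac12\Lambda^{-\alpha}$. Constants $C$ may depend on all these choices, but never on the large scale $T$. We put
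$$\delta:=T^{-\alpha},\qquad h:=\delta^2,\qquad a:=h^{1/(p-1)},\qquad\hbox{so that }a^\gamma/h=1/a.$$
For $R\in\{1,2,4,\dots\}$, $|\cdot|_{t,R}$ is the $\ell^t$ norm on the shell $\{R\le\la n\ra<2R\}$.

We call $c:\Z^N\to\R^L$ {\em $T$-diffuse} if it is supported in $B_{2C_0T}$ and, for all $y$ and all $r\ge1$,
\begin{equation}\label{diffuse}
|c|_1\le T^\kappa,\qquad\sum_{|n-y|\le r}|c|(n)\le T^\kappa\frac rT,\qquad|c|_2\le T^{2\kappa}\delta T^{-1/2}.
\end{equation}
Then $|c|\le h$, and $|c|_\cG\les\delta$ by (\ref{Kato}). Given such a $c$, let
$$\rho^l(n):=\frac{3|c^l(n)|}{(2^{p-1}-2)h}\le1.$$
Let $X^l(n)$ be independent random variables that take the values $-2a\,\mathrm{sgn}\,c^l(n)$, $a\,\mathrm{sgn}\,c^l(n)$ and $0$ with probabilities $\frac13\rho^l(n)$, $\frac23\rho^l(n)$ and $1-\rho^l(n)$. With $Y^l:=|X^l|^\gamma X^l$ we have
\begin{equation}\label{mean}
\E X=0,\qquad\E Y=-c,\qquad\E|Y|\le2|c|,\qquad\E|c+Y|^2\le Ch|c|.
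\end{equation}
Our random wave is $w:=\sum_lX^l*\phi^l$. It solves $Hw=0$.

For independent centered vectors $Z_i$ in a Banach space and $t\ge2$ we use the inequality \cite[Th.~6.20]{LT}
\begin{equation}\label{HJ}
\Big(\E\big\|\textstyle\sum Z_i\big\|^t\Big)^{1/t}\le C_t\,\E\big\|\sum Z_i\big\|+C_t\big(\E\max_i\|Z_i\|^t\big)^{1/t}.
\end{equation}
The space $W^{1,N+1}(Q)$ has type $2$, so there $\E\|\sum Z_i\|\le C(\sum\E\|Z_i\|^2)^{1/2}$ \cite[Ch.~9]{LT}. Consequently $w$, and each of its partial sums, satisfies
\begin{equation}\label{Ros}
\E[w]\le Cm_1,\qquad\E[w]^t\le C_t(m_2^{t/2}+m_t),\qquad\hbox{where }m_t:=\frac{a^t}h\,|c|*\Phi^t.
\end{equation}

\begin{Lem}\label{LemMoments}
We have $\big||c|*\Phi\big|_\infty\les T^{-\nu}$ and
$$|m_2|_\infty\le Ca^2,\qquad|m_\gamma|_1\les1/a,\qquad|m_\gamma|_\cG\les\delta/a,\qquad\sum_nm_2^{\gamma/2}\le CT^{-\eta}.$$
Moreover $m_t\les a^th^{-1}\Phi^t$ outside $B_{4C_0T}$.
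\end{Lem}
\begin{proof}
Let $f:=|c|*\Phi^2$. Summing (\ref{diffuse}) over dyadic radii gives $|c|*\la\cdot\ra^{-s}\les T^{-s}$ for $0<s\le1$. This proves the first bound and $|f|_\infty\les T^{-1}$, hence the bound for $|m_2|_\infty$. The bounds for $m_\gamma$ hold because $\Phi^\gamma\in\ell^1$. The last assertion follows from the support of $c$.

It remains to estimate $\sum m_2^{\gamma/2}$. If $N\ge3$, then $\Phi^2*\Phi^2\le C\la\cdot\ra^{-1}$, so $|f|_2^2\les T^{-1}$. Also $|f|_{3/2+\kappa}\les1$. If $N=2$, then $|f|_{2+\kappa}\les1$. Interpolation gives $\sum f^{\gamma/2}\les T^{-s(\gamma)}$, where $s(\gamma)=\min\{\gamma-3,\frac\gamma2-1\}$ for $N\ge3$ and $s(\gamma)=\frac\gamma2-2$ for $N=2$. On the other hand $(a^2/h)^{\gamma/2}=T^{\alpha\gamma(\gamma-1)/(\gamma+1)}$, and
$$\alpha\gamma\,\frac{\gamma-1}{\gamma+1}<s(\gamma).$$
Indeed, this holds at $\gamma=18/5$ for $N\ge3$ and at $\gamma=7$ for $N=2$, and the left side has slope less than $\frac12$.
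\end{proof}

\begin{Lem}\label{LemW}
With probability tending to $1$ as $T\to\infty$, uniformly in $c$,\\
$(W1)$ $|X|_1\les a/h$;\\
$(W2)$ $\sum_n[w]^t\les a^{t-p+1}$ for $t\in\{\gamma,\,p,\,4(p-1)\}$;\\
$(W3)$ $\sum_{|n|>4C_0T}|n|^{1/2}[w]^{p-1}\le T^{-\eta}$;\\
$(W4)$ $\big|[w]^\gamma\big|_\cG\le T^{-\eta}$.
\end{Lem}
\begin{proof}
The first three bounds follow from Markov's inequality. For $(W2)$ use (\ref{Ros}), $|m_t|_1\les a^t/h$ and $\sum m_2^{t/2}\le Ca^{t-\gamma}$. For $(W3)$ note that $\E[w]^{p-1}\les T^{\alpha(p-3)}\Phi^{p-1}$ outside $B_{4C_0T}$, and that
$$\alpha(p-3)+N+\tfrac12-\tfrac12(p-1)(N-1)<0.$$

For $(W4)$ consider the norms $\|u\|_y:=(\sum_n[u]^\gamma\cG(n-y))^{1/\gamma}$, $y\in\Z^N$. By (\ref{Ros}) and Lemma \ref{LemMoments}, $\E\|w\|_y\le CT^{-\eta}$. Each summand of $w$ has norm at most $Ca$. So (\ref{HJ}) gives $\E\|w\|_y^t\le C_tT^{-\eta t}$ for every $t$. Hence $\|w\|_y\le T^{-\eta/2}$ except with a probability smaller than any power of $T$. This covers all $|y|\le T^{M_0}$, for any fixed $M_0$. For $|y|\ge T^2$, $(W1)$ and (\ref{Gprop}) give $\|w\|_y\le CT|y|^{-\kappa_1}$ with some $\kappa_1>0$. This covers the remaining $y$ if $M_0$ is large.
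\end{proof}

Let $K:=K_{\Lambda T}$, and let $U^l$, $\varrho^l$ be given by Lemma \ref{LemGreen} for $\Psi^l$ at the scale $\Lambda T$. The response to the sampling error is $b'':=\sum_l(c^l+Y^l)*U^l$. We say that a function $b$ satisfies $(B)$ if, for all $n$ and $R$,
$$[b](n)\le(T\la n\ra)^{2\kappa}\delta\la n/T\ra^{-1/2},\qquad\big|[b]\big|_{2,R}\le(TR)^{2\kappa}\delta R^{1/2}.\leqno(B)$$

\begin{Lem}\label{LemNoise}
With probability tending to $1$ as $T\to\infty$, uniformly in $c$, the function $2b''$ satisfies $(B)$, and
$$[b'']\les\delta^{3/2},\qquad|K*(c+Y)|_2\le T^\kappa\delta T^{-1/2}.$$
\end{Lem}
\begin{proof}
The entries of $c+Y$ are independent, centered and bounded by $Ch$. By (\ref{Uest}), $|c|*[U^l]^2$ is bounded both by $C|c|_\cG\les\delta$ and by $CT^\kappa\la n/T\ra^{-1}$. So (\ref{mean}) and (\ref{HJ}) give, for every $t\ge2$,
$$\big(\E[b''](n)^t\big)^{1/t}\le C_t\min\big\{T^{\kappa}\delta^{3/2},\ T^{\kappa/2}\delta\la n/T\ra^{-1/2}\big\}.$$
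Take $t>(N+1)/\kappa$. By Markov's inequality, with probability tending to $1$, $[b''](n)$ is at most $(T\la n\ra)^\kappa$ times this bound for all $n$. This gives the first part of $(B)$. It also gives $[b'']\les\delta^{3/2}$: use the first entry of the minimum for $|n|\le T^2$ and the second otherwise.

By (\ref{Gprop}) and (\ref{Uest}), $\E|[b'']|_{2,R}^2\le ChT^\kappa R$. By (\ref{Kprop}), $|K|_2^2\le C/T$, so $\E|K*(c+Y)|_2^2\le ChT^{\kappa-1}$. Markov's inequality, summed over dyadic $R$, completes the proof.
\end{proof}

\section{Existence of solutions}\label{SecExist}

Our solutions will be small. So we may multiply $g-g_0$ by a cutoff in $s$ and assume that $(G2)$ and $(G3)$ hold for all $s,t\in\R$. We write $g(u)$ for $g(\cdot,u)$.

Fix $\phi\in\cW\setminus\{0\}$. Then $\|g(\eps\phi)\|\le C_*\eps^{p-1}$. Define $T_0$ by $T_0^{-\alpha}=C_*\eps^{p-1}$, and put $T_j:=\Lambda^jT_0$. We shall construct
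$$u_j=v_j+W_j,\qquad v_j=\eps\phi+\sum_{i<j}b_i,\qquad W_j=\sum_{i<j}w_i$$
and coefficients $c_j$. Setting
\begin{equation}\label{defe}
f_j:=Hu_j+c_j*\Psi,\qquad e_j:=g(u_j)-f_j,
\end{equation}
we require the following.\medskip

\noindent$(I1)$ $c_j$ is $T_j$-diffuse and $\|e_j\|\le T_j^{-\alpha}$.

\noindent$(I2)$ For $i<j$, $w_i$ satisfies $(W1)$--$(W4)$ and $b_i$ satisfies $(B)$, with $T=T_i$.

\noindent$(I3)$ For $i<j$, $|f_{i+1}-f_i|\le\beta_i*\Phi^{p-1}$, where $\beta_i$ is supported in $B_{T_{i+1}}$ and $|\beta_i|_1\le CT_i^\kappa$.\medskip

\noindent These conditions hold for $j=0$ with $c_0=0$ and $f_0=0$. Assume them for some $j$ and write $T:=T_j$, $c:=c_j$. Below, constants are independent of $j$ and $\eps$, and $o(1)$ refers to $\eps\to0$, uniformly in $j$.

\begin{Lem}\label{LemOld}
$(a)$ For $t\ge2$ we have $\big|[v_j]\big|_{t,R}\le CR^{\frac1t-\min\{\alpha,\frac12-\frac1t\}+5\kappa}$.\\
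$(b)$ $R^{1/2}\big|[v_j]^\gamma\big|_{2,R}\le CR^{-\eta}$ and $\big|[v_j]^\gamma\big|_\cG=o(1)$.\\
$(c)$ $\sum_n[W_j]^\gamma\les1/a$, $\big|[W_j]^\gamma\big|_\cG=o(1)$, and $[W_j]\le\beta*\Phi$ with $|\beta|_1\les a/h$. The same holds for $W_j+w$ if $w$ satisfies $(W1)$--$(W4)$.\\
$(d)$ The restriction of $e_j$ to the cells $n+Q$ with $|n|>\Lambda T$ has norm $o(1)\delta$.
\end{Lem}
\begin{proof}
Interpolating the two bounds in $(B)$ gives
\begin{equation}\label{bt}
\big|[b_i]\big|_{t,R}\le C(T_iR)^{2\kappa}\,T_i^{-\alpha}R^{1/t}\min\{1,T_i/R\}^{\frac12-\frac1t}.
\end{equation}
Summing over $i$ and adding the contribution of $\eps\phi$ gives $(a)$. The first part of $(b)$ is the case $t=2\gamma$, since $\alpha\gamma>1$. The second part follows from the first, from (\ref{Kato}) and from $\sup[v_j]=o(1)$. Part $(c)$ follows from $(I2)$, Minkowski's inequality and summation of geometric series.

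For $(d)$ we use $|e_j|\le C|v_j|^{p-1}+C|W_j|^{p-1}+|f_j|$. By $(a)$ the first term contributes $\les T^{1-\alpha(p-1)}=\delta T^{1-\alpha\gamma}$. The second and third contribute $\les T^{-1/2}$, by $(W3)$ and $(I3)$ respectively.
\end{proof}

We now describe one step of the iteration. Apply Lemma \ref{LemAtoms} to $e_j$ on each cell with $|n|\le\Lambda T$. Together with Lemma \ref{LemOld}$(d)$ this gives
\begin{equation}\label{dec}
e_j=d*\Psi+Hz+r,\qquad\|r\|\le(\theta+o(1))\delta.
\end{equation}
Here $|d|\le\beta$, and $[z]$ and $|Hz|$ are bounded by $\beta*\Phi^{p-1}$, for a sequence $\beta$ supported in $B_{\Lambda T}$ with $|\beta|_1\le C\delta$. Let $X$, $Y$, $w$, $b''$ be associated with $c$ as in Section \ref{SecRandom}, and put
$$b':=z+\sum_ld^l*U^l,\qquad b_j:=b'+b'',\qquad w_j:=w,\qquad c_{j+1}:=K*(c+Y+d).$$
By (\ref{Uest}), $[b']\le\beta'*\cG$ with $|\beta'|_1\le C\delta$, and $2b'$ satisfies $(B)$ if $\eps$ is small. From (\ref{Ueq}), (\ref{defe}) and (\ref{dec}) we get
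\begin{align}
f_{j+1}&=f_j+(Y+d)*\Psi+Hz+(c+Y+d)*\varrho,\label{newf}\\
e_{j+1}&=E_1+E_2+r-(c+Y+d)*\varrho,\label{newe}
\end{align}
where
$$E_1:=g(u_j+w)-g(u_j)-Y*\Psi,\qquad E_2:=g(u_j+w+b_j)-g(u_j+w).$$

\begin{Lem}\label{LemE1}
$\E\|E_1\|\le CT^{-\eta}\delta$.
\end{Lem}
\begin{proof}
By $(G2)$ and $g(x,0)=0$,
$$|g(x,s+t)-g(x,s)-g(x,t)|\le C(|s|^\gamma|t|+|s||t|^\gamma).$$
Add the summands $X^l(n)\phi^l(\cdot-n)$ of $w$ to $u_j$ one at a time. Each is independent of its predecessors, and its image under $g_0$ is $Y^l(n)\Psi^l(\cdot-n)$. So $(G3)$ and (\ref{Ros}) bound $\E\|E_1\|$ by a constant times
$$\sum_n\Big(([W_j]^\gamma+m_2^{\gamma/2}+m_\gamma)m_1+[W_j]m_\gamma+m_{2p-3}+[v_j]^\gamma m_1+[v_j]m_\gamma\Big).$$
We estimate these five sums with Lemmas \ref{LemMoments} and \ref{LemOld}, and compare with $\delta$ using (\ref{num}).

Since $|m_1|_\infty\les aT^{-\nu}/h$ and $|\Phi*m_\gamma|_\infty\les T^{-\nu}/a$, the first two sums are $\les T^{-\nu}/h=\delta T^{3\alpha-\nu}$. The third is $\les a^\gamma=\delta^{2\gamma/(\gamma+1)}$.

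If $\gamma>4$, then $\sum[v_j]^\gamma\le C$, so the fourth sum is also $\les T^{-\nu}/h$. If $\gamma\le4$, then $N\ge3$ and $a\le T^{-14/125}$. The sum of $[v_j]^\gamma$ over the shell of radius $R$ is at most $CR^{1/5+20\kappa}$, and $m_1\les ah^{-1}/\max\{T,R\}$ there. Hence the fourth sum is $\les ah^{-1}T^{-4/5}\le T^{-44/125}$, while $\delta=T^{-35/125}$.

For the fifth sum write $m_\gamma=\tilde c/a$ with $\tilde c:=|c|*\Phi^\gamma$. By (\ref{diffuse}), $|\tilde c|_{1,R}\les\min\{1,R/T\}$ and $|\tilde c|_2\les\delta T^{-1/2}$. H\"older's inequality with the exponent $t_0$ on each shell gives
$$\sum_n[v_j]\,\tilde c\les(\delta T^{-1/2})^{2/t_0}\sum_RR^{\frac1{t_0}-\alpha+5\kappa}\min\{1,R/T\}^{1-\frac2{t_0}}\les\delta^{1+2/t_0}.$$
Since $1/a=\delta^{-2/(p-1)}$ and $t_0<p-1$, this sum also gains a power of $T$ over $\delta$.
\end{proof}

\begin{Lem}\label{LemE2}
If the conclusions of Lemmas \ref{LemW} and \ref{LemNoise} hold, then $\|E_2\|=o(1)\delta$.
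\end{Lem}
\begin{proof}
By $(G2)$,
$$\|E_2\|\le C\sum_n([v_j]^\gamma+[W_j+w]^\gamma)([b']+[b''])+C\sum_n[b_j]^{p-1}.$$
As $b_j$ satisfies $(B)$ and $p>5$, (\ref{bt}) shows that the last sum is $\les\delta^{p-1}T=\delta T^{1-\alpha\gamma}$. The terms with $b'$ are $o(1)\delta$, by $[b']\le\beta'*\cG$ and Lemma \ref{LemOld}$(b),(c)$. Next,
$$\sum_n[W_j+w]^\gamma[b'']\les\delta^{3/2}/a=\delta^{\frac32-\frac2{p-1}},$$
and the exponent exceeds $1$. Finally, split $\sum[v_j]^\gamma[b'']$ at the radius $R_1:=\delta^{-1/(4N)}$. The inner part is $\les R_1^N\delta^{3/2}=\delta^{5/4}$. By the Cauchy--Schwarz inequality, $(B)$ and Lemma \ref{LemOld}$(b)$, the outer part is at most $C\delta\sum_{R\ge R_1/2}(TR)^{2\kappa}R^{-\eta}=o(1)\delta$.
\end{proof}

\noindent{\it Proof of Theorem \ref{Th1}.} We first complete the induction. By (\ref{mean}), $|Y|_1\le4|c|_1$ with probability at least $\frac12$. So for small $\eps$ there is a value of $X$ for which this bound holds together with the conclusions of Lemmas \ref{LemW} and \ref{LemNoise} and, by Lemma \ref{LemE1} and Markov's inequality, with $\|E_1\|=o(1)\delta$. We fix this value.

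Then $(I2)$ holds for $j+1$. The sequence $c+Y+d$ is supported in $B_{\Lambda T}$ and $|c+Y+d|_1\le6T^\kappa$. Hence (\ref{newf}) gives $(I3)$. Since $6C_0\le\Lambda^\kappa$, (\ref{Kprop}) shows that $c_{j+1}$ has the required support and satisfies the first two bounds in (\ref{diffuse}) at the scale $\Lambda T$. The third bound holds for small $\eps$ because
$$|c_{j+1}|_2\le T^\kappa\delta T^{-1/2}+|K|_2|d|_1\le CT^\kappa\delta T^{-1/2}.$$
By (\ref{dec}), (\ref{newe}) and Lemma \ref{LemE2},
$$\|e_{j+1}\|\le(\theta+o(1))\delta+CT^{\kappa-1}\le\Lambda^{-\alpha}\delta=T_{j+1}^{-\alpha}.$$
So $(I1)$ holds as well. The smallness required of $\eps$ does not depend on $j$, and the induction is complete.

By $(B)$ and $(W2)$ we have $|u_{j+1}-u_j|_\infty\les\delta+a^{3/4}$ at $T=T_j$. At $T=T_0$ the number $a$ is a constant multiple of $\eps^2$. Hence $u_j$ converges uniformly to a function $u_\eps$ with $|u_\eps-\eps\phi|_\infty=o(\eps)$. By Lemma \ref{LemOld}$(a)$ and $(W2)$ with $t=p$, the sequences $[u_j]$ are bounded in $\ell^p$. So $u_\eps\in L^p(\R^N)$ and $u_\eps(x)\to0$ as $|x|\to\infty$. Moreover
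$$g(u_j)-Hu_j=c_j*\Psi+e_j\to0$$
uniformly, because $|c_j|\le T_j^{\kappa-1}$. Thus $u_\eps$ solves (\ref{NSE}), and $u_\eps\in W^{2,t}(\R^N)$ for $p\le t<\infty$ by elliptic regularity. Finally, $\cW\ne\{0\}$ by Lemma \ref{LemWaves}, and $|u_\eps|_\infty=\eps|\phi|_\infty+o(\eps)$ takes infinitely many values. So infinitely many of the $u_\eps$ are geometrically distinct.\hfill$\square$\medskip

\noindent{\it Proof of Theorem \ref{Th2}.} For $\lambda\in\sigma(S)\setminus\cT$ apply Theorem \ref{Th1}. Let $\lambda\notin\sigma(S)$. By $(G3)$, $g(x,s)=o(s)$ uniformly in $x$ as $s\to0$. Together with $(G1)$ and the conditions listed in Theorem \ref{Th2}, these are the hypotheses of Szulkin and Weth \cite[Th.~1.1 and 1.2]{SW} for the potential $V-\lambda$. Their theorems give a ground state in $H^1(\R^N)$ and, for odd $g$, infinitely many geometrically distinct solutions. These vanish at infinity by elliptic regularity.\hfill$\square$

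\section{Flat Fermi surfaces}\label{SecFlat}

We show that flat points of arbitrarily high order occur at regular frequencies.

\begin{Lem}\label{LemExample}
For every integer $m\ge3$ there are a real trigonometric polynomial $V$, a regular $\lambda$ and $k_*\in\R^N$ such that $\lambda$ is a simple eigenvalue of $S(k_*)$ and the corresponding band function satisfies $E(k_*+(\xi,0))=\lambda+O(|\xi|^m)$ for $\xi\in\R^{N-1}$.
\end{Lem}
\begin{proof}
By a dilation, it is enough to find $V$ with frequencies in $\mathbb Q^N$.

{\em Step 1. Choice of the frequencies.} Let $\mathcal P$ be the space of polynomials in $\xi$ of degree less than $m$ without constant term. The {\em jet} of a function $f$ is the Taylor polynomial of $f-f(0)$ in $\mathcal P$. Put $\omega_0:=(0,\dots,0,1)$, $\zeta=(\xi,s)$ and $\ell_\omega(\zeta):=2(\omega-\omega_0)\cdot\zeta$. For unit vectors $\omega,\omega'$ and real $b\ne0$ let
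$$f_{b,\omega,\omega'}(\zeta):=\begin{pmatrix}1&1\end{pmatrix}\begin{pmatrix}\ell_\omega(\zeta)&b\\b&\ell_{\omega'}(\zeta)\end{pmatrix}^{-1}\begin{pmatrix}1\\1\end{pmatrix}.$$
For $s=0$ and $\omega'=\omega$ this equals $2/(b+2\omega\cdot(\xi,0))$. These functions come in pairs of opposite sign. Their jets span $\mathcal P$, since powers of linear forms do. So there are finitely many $f_i=f_{b_i,\omega_i,\omega_i'}$ such that the map sending $(c_i)$ to the jet of $\sum c_if_i(\cdot,s)$ is onto $\mathcal P$ and takes the value $|\xi|^2$ at a point with all $c_i>0$.

This property persists for small $s$ and under small changes of $\omega_i,\omega_i'$. We may therefore assume that the points $\omega_0,\omega_i,\omega_i'$ are rational and distinct, and that no three of them form a right triangle. For unit vectors,
$$|\omega+\omega'-\omega''|^2-1=2(\omega-\omega'')\cdot(\omega'-\omega'').$$
So for three of our points with $\omega'\ne\omega''$, the vector $\omega+\omega'-\omega''$ has length one only if $\omega=\omega''$.

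{\em Step 2. The band function.} Fix a cubic dual lattice containing these points, and let $\Omega$ be the finite set of its unit vectors. For small $\eps>0$ put
\begin{align*}
V(x):={}&2\eps^2\sum_ib_i\cos\big((\omega_i-\omega_i')\cdot x\big)\\
&+2\eps^3\sum_i\sqrt{c_i}\,\Big(\cos\big((\omega_i-\omega_0)\cdot x\big)+\cos\big((\omega_i'-\omega_0)\cdot x\big)\Big).
\end{align*}
We look for an eigenvalue $E=1+2\eps^2s+\eps^4y$ of $S(\eps^2\zeta)$. The Schur complement of $S(\eps^2\zeta)-E$ on the span of $e^{i\omega\cdot x}$, $\omega\in\Omega$, is analytic in all parameters and equals
$$\eps^2\big(\mathrm{diag}(\ell_\omega(\zeta))+B\big)+\eps^3B'+\eps^4(|\zeta|^2-y+B'')+O(\eps^5),$$
where $B$ and $B''$ depend only on the $b_i$. By Step 1, the $\omega_0$-column of $B$ vanishes and $B$ couples $\omega_i$ and $\omega_i'$ only to each other, with entry $b_i$. The $\omega_0$-column of $B'$ has the entries $\sqrt{c_i}$ at $\omega_i$ and $\omega_i'$, and no others.

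Since $\ell_\omega(0,1)\ne0$ for $\omega\ne\omega_0$, we can fix a small $s_0$ such that $\mathrm{diag}(\ell_\omega(0,s_0))+B$ is invertible on the modes $\Omega\setminus\{\omega_0\}$. Eliminating these modes too, we find for $\zeta$ near $(0,s_0)$ a simple eigenvalue with
$$y=|\zeta|^2-\sum_ic_if_i(\zeta)+\mathrm{const}+O(\eps),$$
analytic in $(\zeta,c,\eps)$. By Step 1 and the implicit function theorem there are positive analytic functions $c_i(s,\eps)$, defined near $(s_0,0)$, for which the jet of $y(\cdot,s)$ vanishes.

{\em Step 3. Regularity.} Fix a small $\eps$. Let $V_s$ be the resulting potential and $\lambda(s)$ the eigenvalue at $k_*=\eps^2(0,s)$. Then $\partial_s(V_s-\lambda(s))=-2\eps^2+O(\eps^3)<0$. By Lemma \ref{LemThr}, $\lambda(s)$ is regular for $V_s$ for all but finitely many $s$ near $s_0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{Th3}.} Apply Lemma \ref{LemExample} with $m>(N-1)(q-1)$. We use a test function of Knapp type. Let $\psi_k\ne0$ be a smooth family of $k$-quasiperiodic solutions of $S\psi_k=E(k)\psi_k$ for $k$ near $k_*$. With $\chi\in C_c^\infty(\R^N)$ and $\int\chi=1$, put
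$$\varphi_r:=\int\chi(\xi,\tau)\,\psi_{k_*+(r\xi,r^m\tau)}\,d\xi\,d\tau.$$
This function decays rapidly, and $\varphi_r\to\psi_{k_*}$ locally uniformly as $r\to0$. On the support of $\chi$, the function $r^{-m}\big(E(k_*+(r\xi,r^m\tau))-\lambda\big)$ and all its derivatives are bounded uniformly in $r$. Integration by parts gives, for every $M$,
$$|H\varphi_r(x)|\le C_Mr^m\big(1+r|x'|+r^m|x_N|\big)^{-M},\qquad x=(x',x_N).$$
With $q'=q/(q-1)$ we obtain $|H\varphi_r|_{q'}\le Cr^{m/q-(N-1)/q'}\to0$. If $u\in L^q(\R^N)$ solves $Hu=f\in C_c^\infty(\R^N)$, then
$$\int_{\R^N} f\psi_{k_*}\,dx=\lim_{r\to0}\int_{\R^N} u\,H\varphi_r\,dx=0.$$
So there is no such $u$ when $\int f\psi_{k_*}\,dx\ne0$.\hfill$\square$

\end{document}
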